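\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ri}{\mathbb{R}_\infty}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Trop}{Trop}

\title{Definable functions and the homotopy type of tropicalizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Payne, the Berkovich space of a quasi-projective variety $X$ is the inverse limit of its tropicalizations. We show that the homotopy type of this limit is attained cofinally: every closed embedding of $X$ in a quasi-projective toric variety can be refined to one for which $X^{\an}\to\Trop(X)$ is a homotopy equivalence. This holds in all dimensions and characteristics, for arbitrary singularities, over any algebraically closed complete non-archimedean field, the trivial valuation included. In the first part we prove two factorization theorems over the value group for continuous definable functions. They produce a homotopy equivalence whose coordinates are minima of valuations of polynomials. In the second part, the orthogonality of the residue field and the value group turns this map into a tropicalization.
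\end{abstract}

\maketitle

The Berkovich space $X^{\an}$ of a quasi-projective variety has two well-known polyhedral approximations. Payne \cite{Pay09} proved that it is the inverse limit of the tropicalizations of $X$, taken over closed embeddings in toric varieties. Hrushovski and Loeser \cite{HL} proved that it retracts by deformation onto finite complexes, called skeleta, and that it is the inverse limit of these when $X$ is projective. We refer to \cite{Pay15} for a survey.

A tropicalization is given by finitely many polynomials, but it may have the wrong homotopy type. A skeleton has the right homotopy type, but the retraction onto it is not given as a tropicalization map. This leaves two questions. Is some tropicalization map of $X$ a homotopy equivalence? Are such maps cofinal in Payne's system? We answer both in the affirmative.

Our method resembles, and borrows terminology from, the work of Cubides Kovacsics and Delon \cite{CKD} on $C$-minimal valued fields. They factorize a definable function over the value group, and convert linear bounds there into polynomial bounds in the field \cite[Theorems 3.1 and 4.7]{CKD}. They then control residues by using that definable maps from the residue field to the value group have finite image \cite[Section 5]{CKD}. We take two similar steps, starting from the retraction of Hrushovski and Loeser. In a pure valued field, the existence of a factorization follows from quantifier elimination. The work lies in finding one whose fibres we can control.

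\section{Main results}

Let $K$ be an algebraically closed field, complete for a possibly trivial valuation $v\colon K\to\Ri:=\R\cup\{\infty\}$. Let $\Gamma:=v(K^\times)$, and let $k$ be the residue field. Varieties over $K$ are reduced, but may be reducible and singular. For a closed embedding $\iota$ of $X$ in a toric variety $Y$, we write $\Trop(X,\iota)$ for the image of $X^{\an}$ in the extended tropicalization $\Trop(Y)$ of \cite{Pay09}. For instance, $\Trop(\A^m)=\Ri^m$. An embedding $\iota'\colon X\to Y'$ \emph{refines} $\iota$ if $\iota=p\circ\iota'$ for a toric morphism $p\colon Y'\to Y$.

\begin{theorem*}[later Theorem \ref{thm:toric}]
Every closed embedding of a variety $X$ in a quasi-projective toric variety $Y$ is refined by a closed embedding $\iota'$ in a quasi-projective toric variety $Y'$ such that $X^{\an}\to\Trop(X,\iota')$ is a homotopy equivalence. If $Y$ is an affine space, or is projective, then $Y'$ can be chosen of the same kind.
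\end{theorem*}

It is not enough to add coordinates until all the topology of $X^{\an}$ is visible, because new coordinates can create topology of their own.

\begin{example}
Let $a\in K$ have valuation $0$ and residue different from $1$. The coordinate $x-a$ tropicalizes $\A^1$ onto $\Ri$, and both spaces are contractible. The refinement $(x-a,\ x^2(x-1),\ x(x-1)^2)$ has a tropicalization made of four rays from the origin. Those of directions $(0,2,1)$ and $(0,1,2)$ meet again at $(0,\infty,\infty)$ and form a loop.
\end{example}

We prove a more precise statement, relative to the tropicalization one starts with. A \emph{form} is a homogeneous polynomial in $K[x_0,\dots,x_n]$. A form $f$ of degree $d$ defines a continuous function
\[
\nu(f):=v(f)-d\min_i v(x_i)\colon(\PP^n)^{\an}\to\Ri .
\]
For a tuple $f=(f_1,\dots,f_r)$ of forms, set $\trop_f:=(\nu(f_1),\dots,\nu(f_r))$. When $f$ and a subvariety $X\subseteq\PP^n$ are fixed, we write
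\[
X_E:=X^{\an}\cap\trop_f^{-1}(E)\qquad\text{for }E\subseteq\Ri^r.
\]

A subset of $\R^m$ is \emph{semilinear} if it is a finite boolean combination of half-spaces $\{\ell\geq0\}$. It is \emph{$\Gamma$-rational} if the affine functions $\ell$ can be chosen with rational linear part and constant term in $\Gamma$. The space $\Ri^m$ is a disjoint union of \emph{strata} $\R^J$, where $J$ is the set of finite coordinates. We apply both terms to subsets of $\Ri^m$ stratum by stratum, and to maps through their graphs.

\begin{theorem*}[later Theorem \ref{thm:main}]
Let $X\subseteq\PP^n$ be closed. Every tuple $f$ of $r$ forms extends to a tuple $g$ such that $\trop_g\colon X_E\to\trop_g(X_E)$ is a homotopy equivalence for every locally closed semilinear set $E\subseteq\Ri^r$.
\end{theorem*}

In particular, one tropicalization gives the homotopy types of all the fibres of $\trop_f$ at once. We also show that every irreducible variety has a dense open subset, closed in a torus, whose tropicalization map is a homotopy equivalence (Corollary \ref{cor:torus}).

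The first part of the proof (Sections 3 and 4) uses the following notions.

\begin{definition}\label{def:main}\
\begin{enumerate}
\item Let $U\subseteq\PP^n$ be locally closed. A map $U^{\an}\to\Ri^m$ \emph{factorizes over $\Gamma$}, or is \emph{definable}, if it equals $\Phi\circ\trop_f$ for a tuple $f$ of forms and a $\Gamma$-rational map $\Phi$.
\item A \emph{Fubini--Study function} is a function $\min(\nu(g_1),\dots,\nu(g_q))$, where the $g_j$ are forms.
\item A \emph{chart} is a pair $(U,t)$, where $U=X\cap\{h\neq0\}$ is smooth and irreducible, $X\subseteq\PP^n$ is closed, $h$ is a form and $t=\nu(h)$. If $\Gamma\neq0$, we require the coefficients of $h$ to have positive valuation.
\end{enumerate}
\end{definition}

\begin{theorem*}[$\Gamma$-factorization I, later Theorem \ref{thm:I}]
Let $(U,t)$ be a chart and let $\xi\colon U^{\an}\to\R^m$ be continuous and definable, with first coordinate $t$. There is a continuous definable map $\lambda\colon U^{\an}\to\R^s$, bounded if $\Gamma\neq0$, such that the nonempty fibres of $(\xi,\lambda)$ are contractible.
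\end{theorem*}

\begin{theorem*}[$\Gamma$-factorization II, later Theorem \ref{thm:II}]
Let $(U,t)$ be a chart and let $\lambda\colon U^{\an}\to\R$ be continuous and definable, and bounded if $\Gamma\neq0$. Then a positive integer multiple of $\lambda$ is a difference of two Fubini--Study functions which are finite on $U^{\an}$.
\end{theorem*}

Writing the coordinates of $\lambda$ as differences introduces just one extra function, the common second term. One real function maps each connected fibre onto an interval, so it does not change the homotopy type of the image. By induction on a stratification, we obtain a homotopy equivalence whose coordinates are Fubini--Study functions. In the second part (Sections 5 and 6), we replace each of these by the valuations of generic linear combinations of its forms.

Earlier work has concentrated on \emph{faithful} tropicalizations, which embed a given skeleton. They were constructed for curves by Baker, Payne and Rabinoff \cite{BPR}, and for skeleta of strictly semistable pairs by Gubler, Rabinoff and Werner \cite{GRW}; see also \cite{KY}. Faithfulness does not control the rest of the tropicalization. Continuous sections over a whole tropicalization are known in special cases, such as Mumford curves \cite{Jell} and Grassmannians of planes \cite{CHW}. To our knowledge, even the existence of one tropicalization map which is a homotopy equivalence was open for general smooth projective varieties.

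Some ingredients have predecessors. Fubini--Study functions are standard in non-archimedean pluripotential theory \cite{BE}. The relation between Lipschitz conditions and tropical rational functions, which underlies the end of the proof of Theorem \ref{thm:II}, appears in \cite{DHLY}. Tropicalizations in generic linear coordinates were studied by R\"omer and Schmitz \cite{RS}.

Section 2 collects the results we quote. Section 3 contains the two $\Gamma$-factorizations, and Section 4 the induction on strata. Generic forms are treated in Section 5, and the main theorems are deduced in Section 6.

\section{Preliminaries and auxiliary results}

Semilinear sets and $\Gamma$-rational sets are both closed under boolean operations and projections, hence under first-order definitions. Semilinear functions are piecewise affine with finitely many pieces, and semilinear families of nonempty sets have semilinear choice functions. The increasing homeomorphism
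\[
\kappa\colon\Ri\to(-1,1],\qquad \kappa(u)=u/(1+|u|),\quad\kappa(\infty)=1,
\]
makes semilinear sets and maps semialgebraic. In particular, a semilinear set has the homotopy type of a finite complex.

Fix an algebraically closed valued extension $L$ of $K$ with value group $\R$. We use quantifier elimination in the following form (see \cite[Theorem 2.1.1]{HHM}).

\begin{theorem}\label{thm:qe}
Every $K$-definable set of pairs $(c,u)\in L^a\times\Ri^b$ is given by a $\Gamma$-rational condition on $u$ and on finitely many valuations $v(p(c))$, where the $p$ are nonzero polynomials over $K$. If $\varphi$ is a definable map on $U^{\an}$, then $\varphi(U^{\an})=\varphi(U(L))$, and this set is $\Gamma$-rational.
\end{theorem}

This explains the word ``definable'' in Definition \ref{def:main}. Take homogeneous coordinates $x$ with $\min v(x_i)=0$. A $K$-definable function $U(L)\to\Ri$ is a $\Gamma$-rational function of finitely many $v(p(x))$. Multiplying $x$ by a unit with generic residue replaces $v(p(x))$ by the least valuation of the homogeneous parts of $p$ at $x$. So the function factorizes over $\Gamma$.

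\begin{theorem}[Hrushovski--Loeser]\label{thm:HL}
Let $U\subseteq\PP^n$ be locally closed and let $\xi\colon U^{\an}\to\Ri^m$ be continuous and definable. There are a continuous definable map $\varphi=(\xi,\varphi')\colon U^{\an}\to\Ri^m\times\Ri^w$ with image $P$, a continuous section $\sigma\colon P\to U^{\an}$ of $\varphi$, and a homotopy from the identity to $\sigma\circ\varphi$ which preserves $\varphi$. In particular, $\varphi^{-1}(P')\to P'$ is a homotopy equivalence for every $P'\subseteq P$.
\end{theorem}

This is \cite[Theorem 11.1.1]{HL} over the base $K$, transferred to Berkovich spaces as in \cite[Chapter 14]{HL}; see also the introduction of \cite{Duc}. That theorem gives a definable deformation retraction $(H_s)_{0\leq s\leq1}$ which preserves $\xi$ and satisfies $H_1\circ H_s=H_1$. It also gives a definable homeomorphism $\alpha$ from the image of $H_1$ onto a $\Gamma$-rational set. No extension of scalars is needed, as $K$ is algebraically closed. One takes $\varphi'=\alpha\circ H_1$.

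We need three facts from topology. The first follows from the triangulation of semialgebraic functions \cite[Chapter 9]{BCR}. The second follows from Smale's mapping theorem \cite{Sm}, and the third is a case of \cite[Theorem 6]{McC}.

\begin{theorem}\label{thm:top}\
\begin{enumerate}
\item Let $A$ be a compact semilinear set and $b\colon A\to\Ri$ a continuous semilinear function. For all large $C\in\R$, the set $\{b=\infty\}$ is a deformation retract of $\{b\geq C\}$ and of $\{b>C\}$.
\item A proper continuous semilinear surjection between locally compact semilinear sets is a homotopy equivalence if its fibres are contractible.
\item A continuous map to the union of two open sets $B_1,B_2$ is a weak homotopy equivalence if it is one over $B_1$, over $B_2$ and over $B_1\cap B_2$.
\end{enumerate}
\end{theorem}

Since $\nu(gg')=\nu(g)+\nu(g')$, Fubini--Study functions are closed under sums as well as minima. They include the constants in $\Gamma$. Since $\nu(g)=\min_i\nu(x_i^eg)$, each can be written with forms of a single degree $d$, for every large $d$.

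If $(U,t)$ is a chart, then $t\colon U^{\an}\to[0,\infty)$ is proper, because $X^{\an}$ is compact. If $\Gamma\neq0$, there is a positive $\gamma_0\in\Gamma$ with $t\geq\gamma_0$. So $t$ can vanish only when the valuation is trivial. The next lemma is the form that polynomial boundedness takes here. Note that $Mt=\nu(h^M)$.

\begin{lemma}\label{lem:linear}
Let $(U,t)$ be a chart and let $\zeta\colon U^{\an}\to\R^m$ be continuous and definable, with first coordinate $t$. For every $\Gamma$-rational function $\theta\colon\zeta(U^{\an})\to\R$, continuous or not, there is an integer $M>0$ such that $|\theta|\leq Mt$.
\end{lemma}

\begin{proof}
The maximum of $\|\zeta\|_\infty$ on the compact set $\{t=\tau\}$ is a $\Gamma$-rational function of $\tau$. This function and $\theta$ are piecewise affine with constant terms in $\Gamma$. Hence $|\theta|\leq M't+\gamma$ for some integer $M'$ and some $\gamma\in\Gamma$. If $\Gamma=0$ then $\gamma=0$. Otherwise $\gamma$ is bounded by a multiple of $\gamma_0\leq t$.
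\end{proof}

\section{$\Gamma$-factorization}

The map $\varphi$ of Theorem \ref{thm:HL} has contractible fibres, but its coordinates may take the value $\infty$. We first remove these values.

\begin{theorem}[$\Gamma$-factorization I]\label{thm:I}
Let $(U,t)$ be a chart and let $\xi\colon U^{\an}\to\R^m$ be continuous and definable, with first coordinate $t$. There is a continuous definable map $\lambda\colon U^{\an}\to\R^s$, bounded if $\Gamma\neq0$, such that $\zeta=(\xi,\lambda)$ induces a homotopy equivalence
\[
\zeta^{-1}(E)\longrightarrow E\cap\zeta(U^{\an})
\]
for every locally closed semilinear set $E$. In particular, the nonempty fibres of $\zeta$ are contractible.
\end{theorem}

\begin{proof}
Let $\varphi$ and $P$ be given by Theorem \ref{thm:HL}. Since $t$ is proper on $U^{\an}$, the set $P$ is closed in $\R^m\times\Ri^w$ and $t$ is proper on $P$. We write the points of $P$ as $(y,u)$ and identify $\xi$ with $y$. By Theorems \ref{thm:HL} and \ref{thm:top}(2), it suffices to find a continuous $\Gamma$-rational map $\lambda\colon P\to\R^s$, bounded if $\Gamma\neq0$, such that the nonempty fibres of $(\xi,\lambda)$ in $P$ are contractible.

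List the subsets of $\{1,\dots,w\}$ as $J_1,J_2,\dots$ by non-decreasing cardinality. Let $P_a$ be the set of points of $P$ whose set of finite $u$-coordinates is among $J_1,\dots,J_a$. It is closed in $P$, and $P_0=\emptyset$. Starting from $\zeta=\xi$, we add coordinates to $\zeta$, defined on all of $P$, so as to obtain successively:
\begin{equation}\tag{$*_a$}
\text{the nonempty fibres of $\zeta|P_a$ on which $t>0$ are contractible.}
\end{equation}

Assume $(*_{a-1})$. Put $J:=J_a$, $P^\circ:=P_a\setminus P_{a-1}$ and
\[
b:=\max(\{0\}\cup\{u_j:j\in J\})\colon P\to[0,\infty].
\]
No earlier set in the list contains $J$, so $P_{a-1}=P_a\cap\{b=\infty\}$. For $z\in\zeta(P)$ and $C\in\Ri$, let
\[
F_z^C:=P_a\cap\{\zeta=z,\ b\geq C\}.
\]
These sets are compact. We write $t(z)$ for the first coordinate of $z$.

\begin{claim}\label{cl:cone}
There is an integer $M>0$ such that $F_z^{Mt(z)}$ is empty or contractible whenever $t(z)>0$.
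\end{claim}

The set $P^\circ$ is closed in $\R^m\times\R^J$. Write it as a finite union of closed convex $\Gamma$-rational polyhedra $\Delta_i$ on which $\zeta$ and $b$ are affine. For each intersection $\Delta$ of some of the $\Delta_i$, the set $b(\Delta\cap\{\zeta=z\})$ is a closed interval, possibly empty or unbounded. Let $\theta(z)$ be the maximum of $0$ and of the finite endpoints of all these intervals. The function $\theta$ is $\Gamma$-rational. By Lemma \ref{lem:linear}, there is $M$ such that $\theta(z)<Mt(z)$ whenever $t(z)>0$.

Fix such a $z$ and a real $C\geq Mt(z)$. For each $\Delta$, the compact convex sets
\[
\Delta\cap\{\zeta=z,\ b=C\}\quad\subseteq\quad\Delta\cap\{\zeta=z,\ Mt(z)\leq b\leq C\}
\]
are both empty or both nonempty. By the nerve theorem, the inclusion of their unions over the $\Delta_i$ is a homotopy equivalence. As these unions are compact polyhedra, the smaller is a strong deformation retract of the larger. Therefore $F_z^C$ is a deformation retract of $F_z^{Mt(z)}$. For large $C$, Theorem \ref{thm:top}(1) shows that $F_z^\infty$ is a deformation retract of $F_z^C$. Finally, $F_z^\infty$ is a fibre of $\zeta|P_{a-1}$. The claim follows from $(*_{a-1})$.

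\medskip

Define a continuous function on $P$ by
\[
c:=\begin{cases}\max(0,\min(\gamma_0,Mt-b))&\text{if }\Gamma\neq0,\\ \max(0,Mt-b)&\text{if }\Gamma=0.\end{cases}
\]
It vanishes exactly where $b\geq Mt$. Choose $\Gamma$-rational affine functions $\ell_1,\dots,\ell_q$ on $\R^m\times\R^J$ such that $P^\circ$ is a union of cells on which $\zeta$ and $c$ are affine. Here a cell is the convex set obtained by prescribing the sign ($+$, $0$ or $-$) of every $\ell_i$. Set
\[
\lambda_i:=\max(-c,\min(\ell_i,c))\ \text{ on }\{b<\infty\},\qquad \lambda_i:=0\ \text{ on }\{b=\infty\}.
\]
Since $|\lambda_i|\leq c$, these functions are continuous on $P$, and bounded if $\Gamma\neq0$.

We check $(*_a)$ for $(\zeta,c,\lambda_1,\dots,\lambda_q)$. A fibre in $P_a$ on which $c=0$ is a set $F_z^{Mt(z)}$, and Claim \ref{cl:cone} applies. A fibre on which $c=c_0>0$ lies in $P^\circ$. There $\ell_i$ and $\lambda_i$ have the same sign, so the fibre lies in one cell. In that cell it is defined by fixing the affine functions $\zeta$ and $c$ and, for each $i$, by fixing $\ell_i$ or requiring $\ell_i\geq c_0$ or $\ell_i\leq-c_0$. Hence it is convex. This completes the induction.

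We now have a map $\zeta$ whose nonempty fibres in $P\cap\{t>0\}$ are contractible. If $\Gamma\neq0$ we are done. If $\Gamma=0$, all coordinates of $\zeta$ vanish on $\{t=0\}$ by Lemma \ref{lem:linear}, so $P\cap\{t=0\}$ is a single fibre. It is homotopy equivalent to $U^{\an}\cap\{t=0\}$, the space of valuations which have a centre on $U$. For a smooth irreducible variety over a trivially valued perfect field this space is contractible, by Thuillier's retraction theorem \cite[Section 3]{Thu} applied with empty boundary.
\end{proof}

\begin{theorem}[$\Gamma$-factorization II]\label{thm:II}
Let $(U,t)$ be a chart and let $\lambda\colon U^{\an}\to\R$ be continuous and definable, and bounded if $\Gamma\neq0$. There are an integer $e>0$ and Fubini--Study functions $\mu,\mu'$, finite on $U^{\an}$, such that $e\lambda=\mu-\mu'$.
\end{theorem}

\begin{proof}
Let $\mathcal G$ be the set of functions $(\mu-\mu')/e$ as in the statement. It is a $\Q$-vector space containing the constants in $\Gamma$. It is closed under minima, hence under maxima, since
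\[
\min(\mu_1-\mu_1',\mu_2-\mu_2')=\min(\mu_1+\mu_2',\mu_2+\mu_1')-(\mu_1'+\mu_2').
\]
Write $\lambda=\Phi(t,\nu(f_1),\dots,\nu(f_r))$, where $\Phi$ is a $\Gamma$-rational function on the image $T\subseteq\R\times\Ri^r$ of $(t,\trop_f)$. The map $U^{\an}\to T$ is proper and surjective, so $\Phi$ is continuous.

\begin{claim}\label{cl:trunc}
There is an integer $M>0$ such that, for $(\tau,u)\in T$, the value $\Phi(\tau,u)$ depends only on $\tau$ and on the numbers $\min(u_i,M\tau)$.
\end{claim}

Fix $\tau$, and let $T_\tau$ be the corresponding compact fibre of $T$. Say that $C\geq0$ is \emph{good} if $\Phi|T_\tau$ depends only on the numbers $\min(u_i,C)$. Any number larger than a good one is good.

Suppose that no $C$ is good. Choose semilinearly points $u(C),u'(C)\in T_\tau$ which have the same truncation at $C$ and different values of $\Phi$. For large $C$, each of their coordinates is $\infty$ or is affine in $C$. Being bounded below, it is either a finite constant or has limit $\infty$. Since the truncations agree, $u(C)$ and $u'(C)$ have the same limit in $T_\tau$. The values of $\Phi$ at these points are eventually affine in $C$, and converge to the value at that limit. So they are eventually constant and equal, a contradiction.

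The infimum $\theta(\tau)$ of the good numbers is a $\Gamma$-rational function of $\tau$. By Lemma \ref{lem:linear}, there is $M$ with $\theta(\tau)<M\tau$ for $\tau>0$. The same lemma, applied to $(t,\lambda)$, shows that $\lambda$ vanishes on $\{t=0\}$. This proves the claim.

\medskip

Consider the map
\[
\psi:=\big(t,\min(\nu(f_1),Mt),\dots,\min(\nu(f_r),Mt)\big)\colon U^{\an}\to\R^{r+1}.
\]
It is proper and its coordinates lie in $\mathcal G$. By Claim \ref{cl:trunc}, $\lambda=\Psi\circ\psi$ for a continuous $\Gamma$-rational function $\Psi$ on the closed set $T':=\psi(U^{\an})$. Write $T'$ as a finite union of nonempty $\Gamma$-rational polyhedra $\Delta_a=\bigcap_j\{\ell_{aj}\geq0\}$, on which $\Psi$ agrees with a $\Gamma$-rational affine function $A_a$. Put $d_a:=\max(0,\max_j(-\ell_{aj}))$. It suffices to show that, for a large integer $C$,
\[
\Psi=\min_a\,(A_a+Cd_a)\quad\text{on }T',
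\]
since then $\lambda\in\mathcal G$. On $\Delta_b$ the term of index $b$ equals $\Psi$. So we must bound $A_b-A_a$ by a multiple of $d_a$ on $\Delta_b$.

We use Hoffman's inequality \cite{Hof}: the distance to a nonempty polyhedron is at most a constant times the largest violation of its defining inequalities. If $\Delta_a\cap\Delta_b\neq\emptyset$, then $A_b-A_a$ vanishes on this intersection, and Hoffman's inequality for the intersection gives the bound. This is always the case when $\Gamma=0$, since the polyhedra are then cones.

If $\Delta_a\cap\Delta_b=\emptyset$, then $\Gamma\neq0$ and $\Psi$ is bounded. Comparing a point of $\Delta_b$ with a nearest point of $\Delta_a$ gives $A_b-A_a\leq2\sup|\Psi|+C'd_a$ on $\Delta_b$, for some constant $C'$. The piecewise affine function $d_a$ attains its infimum on $\Delta_b$, and this infimum is positive. The bound follows.
\end{proof}

\section{Homotopy equivalences given by Fubini--Study functions}

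\begin{theorem}\label{thm:FS}
Let $X\subseteq\PP^n$ be closed and let $f$ be a tuple of $r$ forms. There is a tuple $\mu$ of Fubini--Study functions such that $N:=(\trop_f,\mu)$ induces a homotopy equivalence $X_E\to N(X_E)$ for every locally closed semilinear set $E\subseteq\Ri^r$.
\end{theorem}

\begin{proof}
By Theorems \ref{thm:qe} and \ref{thm:HL}, both $X_E$ and $N(X_E)$ have the homotopy type of a finite complex. So weak homotopy equivalences suffice. Every compact subset of $E$ lies in a compact semilinear subset of $E$, namely the trace on $E$ of a finite union of small closed boxes. We may therefore restrict to compact $E$.

We argue by noetherian induction on $X$, the empty case being trivial. Choose a chart $(U,t)$, with $U=X\cap\{h\neq0\}$, such that each $f_i$ vanishes on $U$ either everywhere or nowhere. To do so, fix an irreducible component of $X$. Take $h$ nonzero on it, but vanishing on the other components, on the singular locus, and on the zeros of those $f_i$ which are not identically zero on the chosen component. Let $Z:=X\setminus U$, so that $Z^{\an}=X^{\an}\cap\{t=\infty\}$.

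Let $\eta$ be a tuple of Fubini--Study functions which satisfies the theorem for $Z$. Replace each $\eta_j$ by $\min(\eta_j,t)$. This does not change it on $Z^{\an}$, and makes it finite on $U^{\an}$. Let $\xi$ consist of $t$, of $\eta$, and of those $\nu(f_i)$ which are finite on $U^{\an}$. Let $\lambda=(\lambda_1,\dots,\lambda_s)$ and $\zeta=(\xi,\lambda)$ be given by Theorem \ref{thm:I}.

By Theorem \ref{thm:II}, and since Fubini--Study functions are closed under sums, there are an integer $e>0$ and Fubini--Study functions $\mu_0,\dots,\mu_s$, finite on $U^{\an}$, such that
\[
e\lambda_j=\mu_j-\mu_0\quad\text{on }U^{\an}\qquad(1\leq j\leq s).
\]
After adding $t$ to all of them, we may assume that they equal $\infty$ on $Z^{\an}$. We show that
\[
N:=(\trop_f,t,\eta,\mu_0,\dots,\mu_s)
\]
has the required property.

\begin{claim}\label{cl:open}
Let $V:=\xi^{-1}(E')\subseteq U^{\an}$, where $E'$ is locally closed and semilinear. Then $N\colon V\to N(V)$ is a homotopy equivalence.
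\end{claim}

On $U^{\an}$, the maps $N$ and $(\zeta,\mu_0)$ differ only by an invertible linear map and by coordinates which are identically $\infty$. The resulting projection $N(V)\to\zeta(V)$ is proper, because $t$ is proper on $U^{\an}$ and $V$ is a union of fibres of $\zeta$. Its fibres are the images under $\mu_0$ of fibres of $\zeta$. The latter are compact and connected, so the former are compact intervals. By Theorem \ref{thm:top}(2), the projection is a homotopy equivalence. So is $\zeta\colon V\to\zeta(V)$ by Theorem \ref{thm:I}, and the claim follows.

\begin{claim}\label{cl:closed}
Let $E$ be compact and semilinear. For large $C$, the map $N$ is a homotopy equivalence from $X_E\cap\{t>C\}$ to $N(X_E)\cap\{t>C\}$.
\end{claim}

On $Z^{\an}$, the map $N$ consists of $(\trop_f,\eta)$ and of constant coordinates. So $Z_E\to N(Z_E)$ is a homotopy equivalence by the choice of $\eta$. We have $N(Z_E)=N(X_E)\cap\{t=\infty\}$, and $N(X_E)$ is compact and semilinear. By Theorem \ref{thm:top}(1), the inclusion $N(Z_E)\subseteq N(X_E)\cap\{t>C\}$ is a homotopy equivalence for large $C$. The same holds for $Z_E\subseteq X_E\cap\{t>C\}$: apply Theorem \ref{thm:HL} to $X$ and $(\trop_f,t)$, and then Theorem \ref{thm:top}(1) to the compact semilinear set $\varphi(X_E)$. This proves the claim.

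\medskip

Cover $N(X_E)$ by its open subsets $\{t<\infty\}$ and $\{t>C\}$. The map $N$ is a homotopy equivalence over the second by Claim \ref{cl:closed}. It is one over the first and over the intersection by Claim \ref{cl:open}. We conclude by Theorem \ref{thm:top}(3).
\end{proof}

\section{Generic forms}

We now replace each minimum of valuations by a tuple of valuations. Taking the forms which occur in the minimum could create new topology. Generic linear combinations of them do not, because a definable family of subsets of $\Ri^m$ is constant on parameters with generic residue.

\begin{theorem}\label{thm:generic}
Let $X\subseteq\PP^n$ be closed, let $f$ be a tuple of forms, let $\mu_1,\dots,\mu_s$ be Fubini--Study functions, and put $N:=(\trop_f,\mu_1,\dots,\mu_s)$. For every large $d$ there is a finite family $G=(G_{il})$ of forms of degree $d$ such that, with $\Theta:=\trop_{(f,G)}(X^{\an})$:
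\begin{enumerate}
\item $\mu_i=\min_l\nu(G_{il})$ for every $i$;
\item if $(y,u)\in\Theta$ and $\min_{l'}u_{il'}\leq u'_{il}\leq u_{il}$ for all $i,l$, then $(y,u')\in\Theta$;
\item the map $\pi\colon\Theta\to N(X^{\an})$, $(y,u)\mapsto(y,(\min_lu_{il})_i)$, is a homotopy equivalence over every subset of $N(X^{\an})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\mu_i=\min_{j\leq q}\nu(g_{ij})$, with forms $g_{ij}$ of degree $d$. For a tuple $c=(c_{ilj})$ of $s$ square matrices of size $q$ over the valuation ring of $L$, put
\[
G^c_{il}:=\sum_jc_{ilj}\,g_{ij},\qquad\Theta(c):=\trop_{(f,G^c)}(X(L)).
\]
The family $\Theta(c)$ is $K$-definable. By Theorem \ref{thm:qe}, $\Theta(c)$ depends only on finitely many valuations $v(p(c))$, where the $p$ are nonzero polynomials over $K$. Include the determinants of the $s$ matrices among the $p$, and scale each $p$ so that the least valuation of its coefficients is $0$. Let $\Omega$ be the dense open subset of affine space over $k$ on which none of their reductions vanishes. Then $\Theta(c)$ is the same set for all $c$ with residue in $\Omega$.

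Since $k$ is infinite, we can fix such a tuple $c$ with entries in $K$. Let $G:=G^c$, so that $\Theta=\Theta(c)$. The matrices are invertible over the valuation ring, which gives (1).

For (2), choose $x\in X(L)$ above $(y,u)$, with homogeneous coordinates of least valuation $0$. Put $m_i:=\min_lu_{il}=\mu_i(x)$, and choose $j(i)$ with $v(g_{i\,j(i)}(x))=m_i$. For each pair $(i,l)$ with $u'_{il}<u_{il}$, add to $c_{i\,l\,j(i)}$ an element $\varepsilon_{il}\in L$ of valuation $u'_{il}-m_i\geq0$. The resulting tuple $c'$ satisfies
\[
v(G^{c'}_{il}(x))=u'_{il}\quad\text{for all }i,l.
\]
Only the $\varepsilon_{il}$ of valuation $0$ affect the residue of $c'$. The condition that this residue lie in $\Omega$ is Zariski open in their residues, and it holds when these are all zero. So it also holds for some choice of nonzero residues. For that choice, $(y,u')\in\Theta(c')=\Theta$.

For (3), note that by (2) the map $\pi$ has a continuous section, given by $u_{il}=m_i$. The formula
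\begin{equation}\label{eq:hom}
u_{il}(\tau):=\kappa^{-1}\big((1-\tau)\kappa(u_{il})+\tau\kappa(m_i)\big),\qquad0\leq\tau\leq1,
\end{equation}
defines a homotopy which stays in $\Theta$, again by (2). It preserves $\pi$ and retracts $\Theta$ onto the image of the section.
\end{proof}

\section{Toric embeddings}

\begin{theorem}\label{thm:main}
Let $X\subseteq\PP^n$ be closed and let $f$ be a tuple of $r$ forms. For every large $d$ there is a tuple $G$ of forms of degree $d$ such that, for $g=(f,G)$, the map $\trop_g\colon X_E\to\trop_g(X_E)$ is a homotopy equivalence for every locally closed semilinear set $E\subseteq\Ri^r$.
\end{theorem}

\begin{proof}
Take $N$ from Theorem \ref{thm:FS}, and then $G$ and $\pi$ from Theorem \ref{thm:generic}. We have $N=\pi\circ\trop_g$ and $\trop_g(X_E)=\pi^{-1}(N(X_E))$. Both $N\colon X_E\to N(X_E)$ and $\pi\colon\trop_g(X_E)\to N(X_E)$ are homotopy equivalences, hence so is $\trop_g$.
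\end{proof}

\begin{theorem}\label{thm:toric}
Let $\iota$ be a closed embedding of a variety $X$ in a quasi-projective toric variety $Y$. Then $\iota$ is refined by a closed embedding $\iota'$ in a quasi-projective toric variety $Y'$ such that $X^{\an}\to\Trop(X,\iota')$ is a homotopy equivalence. If $Y$ is an affine space, or is projective, then $Y'$ can be chosen of the same kind.
\end{theorem}

\begin{proof}
Monomial sections of a very ample line bundle embed $Y$ equivariantly as a closed subvariety of a torus-invariant open subset $W\subseteq\PP^n$. For $Y=\A^n$ we take the standard embedding. Let $f:=(x_0,\dots,x_n)$. The map $\trop_f$ identifies $\Trop(W)$ with a locally closed semilinear set $E\subseteq\Ri^{n+1}$, and $\Trop(Y)$ with a closed subset of $E$. If $\overline X$ is the closure of $X$ in $\PP^n$, then $X^{\an}=\overline X_E$.

Let $G=(G_1,\dots,G_a)$, of degree $d$, be given by Theorem \ref{thm:main} for $\overline X$ and $f$. Let $Y'$ be the total space of $\mathcal O(d)^{\oplus a}$ over $Y$. It is a quasi-projective toric variety, and the section $G$ gives a closed embedding $\iota'\colon X\to Y'$ which refines $\iota$. Over $\{x_i\neq0\}$, the fibre coordinates of $\iota'$ are the functions $G_j/x_i^d$, and
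\[
v(G_j/x_i^d)=\nu(G_j)-d\,\nu(x_i).
\]
These formulas identify $\Trop(X,\iota')$ with $\trop_{(f,G)}(X^{\an})$, compatibly with the maps from $X^{\an}$. This proves the first assertion. If $Y=\A^n$, then $Y'=\A^{n+a}$. If $Y$ is projective, then so is $X$, and we may replace $Y'$ by its projective completion without changing $\Trop(X,\iota')$.
\end{proof}

\begin{corollary}
Let $X$ be a quasi-projective variety. Then $X^{\an}$ is the inverse limit of a system of tropicalizations in which all projections and transition maps are homotopy equivalences. If $X$ is affine, embeddings in affine spaces suffice.
\end{corollary}

\begin{proof}
By \cite[Theorems 1.1 and 4.2]{Pay09}, $X^{\an}$ is the limit of the $\Trop(X,\iota)$ over closed embeddings in quasi-projective toric varieties, or in affine spaces if $X$ is affine. Theorem \ref{thm:toric} gives a cofinal subsystem whose projections are homotopy equivalences. Its transition maps are then homotopy equivalences too.
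\end{proof}

\begin{corollary}
Let $X\subseteq\PP^n$ be closed. For every large $d$ there is an embedding of $X$ in a projective space by forms of degree $d$ whose tropicalization map is a homotopy equivalence.
\end{corollary}

\begin{proof}
Take $G$ from Theorem \ref{thm:main} with $f=(x_0,\dots,x_n)$, and embed $X$ by $G$ and all monomials of degree $d$. The compact space $\trop_{(f,G)}(X^{\an})$ maps continuously and bijectively onto the resulting tropicalization.
\end{proof}

\begin{corollary}\label{cor:torus}
Every irreducible variety $X$ has a dense open subset $U'$ with a closed embedding in a torus such that $U'^{\an}\to\Trop(U')$ is a homotopy equivalence.
\end{corollary}

\begin{proof}
We may assume that $X$ is closed in $\PP^n$ and lies in no coordinate hyperplane. Carry out the proof of Theorem \ref{thm:FS} with $f=(x_0,\dots,x_n)$, choosing the chart $U$ \'etale over an affine space. The map $N$ is finite-valued on $U^{\an}$, and $U^{\an}\to N(U^{\an})$ is a homotopy equivalence by Claim \ref{cl:open}. Take $G$, $\Theta$ and $\pi$ from Theorem \ref{thm:generic}, and let $U'\subseteq X$ be the locus where no $x_j$ and no $G_{il}$ vanishes. Since $t$ is a coordinate of $N$, we have $U'\subseteq U$.

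The functions $x_j/x_0$ and $G_{il}/x_0^d$ embed $U'$ as a closed subvariety of a torus, and $\Trop(U')$ is identified with the set of points of $\Theta$ with finite coordinates. The homotopy \eqref{eq:hom} retracts this set onto the image of the section over $N(U^{\an})$. So $U'$ is nonempty and $\pi\colon\Trop(U')\to N(U^{\an})$ is a homotopy equivalence. Finally, the inclusion of a dense Zariski open subset in the smooth variety $U$ induces a homotopy equivalence of Berkovich spaces, by the inflation homotopy of \cite[Section 10.3 and Chapter 12]{HL}. Thus $U'^{\an}\to N(U^{\an})$ is a homotopy equivalence, and the result follows.
\end{proof}

We used that $K$ is algebraically closed, and the proof of Theorem \ref{thm:generic} needs an infinite residue field. We leave the following open.

\begin{question}
Does Theorem \ref{thm:toric} hold over $\Q_p$, with embeddings defined over $\Q_p$?
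\end{question}

\end{document}
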